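\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\ub}{\underline b}\newcommand{\uc}{\underline c}
\newcommand{\ug}{\underline g}\newcommand{\uh}{\underline h}
\newcommand{\ui}{\underline i}\newcommand{\uu}{\underline u}
\newcommand{\uv}{\underline v}\newcommand{\uw}{\underline w}
\newcommand{\ux}{\underline x}\newcommand{\uy}{\underline y}
\newcommand{\uz}{\underline z}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\Q}{\mathbb Q}\newcommand{\I}{\mathbb I}
\newcommand{\BReach}{\mathsf{BReach}}\newcommand{\Alive}{\mathit{Alive}}

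\title{Backward Reachability of Array-based Systems:\\
the Exact Boundary of Termination}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Backward reachability decides the safety of array-based systems whenever
their configurations are well-quasi-ordered by embeddings. Ghilardi and
Ranise established this sufficient condition for locally finite theories of
indexes and data.

We prove that, under the same hypotheses, the condition is also necessary.
For systems that may use auxiliary Boolean arrays, the following are
equivalent: configurations are well-quasi-ordered, backward reachability
always terminates, every safe system has a universal invariant, and safety is
decidable. The proof rests on a structure theorem for hereditary classes of
finite relational structures. It also shows that such a class is
well-quasi-ordered with two labels only if it is so with labels from any
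well-quasi-order. This settles a conjecture of Pouzet for every finite
signature; the case of graphs was proved recently.
\end{abstract}

\section{Introduction}

An array-based system describes a network of processes, or a program working
on arrays, by means of two theories: $T_I$ for the indexes and $T_E$ for the
data. Its safety can be analysed by computing pre-images of the unsafe states
until nothing new appears. Ghilardi and Ranise~\cite{GR}, building
on~\cite{ACJT,GNRZ}, proved that this procedure, called $\BReach$, terminates
if the embedding pre-order on configurations is a well-quasi-order (wqo). They
also gave a complete search procedure for universal invariants, and an example
of theories for which safety is undecidable.

This leaves a gap. The configurations might contain an infinite antichain for
reasons that no transition system can detect. One could then hope to obtain
termination by another argument, to recover it by invariant synthesis, or to
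decide safety by another algorithm. We show that none of this can happen.

\subsection{The boundary of termination}

Fix the two theories, and allow systems to use auxiliary Boolean arrays, which
we call flags. Our main result (Theorem~\ref{thm:main}) says that \emph{either
the configurations are well-quasi-ordered for every number of flags, or safety
is undecidable}. In the second case some safe system has no universal
invariant, and $\BReach$ diverges on it. We assume nothing beyond the
hypotheses under which the sufficient condition was proved. Moreover, the wqo
condition need only be checked with two flags, and with one flag if the only
function symbols of $T_I$ are constants.

The difficulty is to turn an arbitrary antichain into something that a system
can compute with. The object we extract is a \emph{long wave}: a fixed
existential formula, applied repeatedly to a set of indexes, that can take
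arbitrarily long to reach a target. A system can use a long wave to certify
that none of its processes has crashed, and this allows it to simulate counter
machines faithfully.

\subsection{Labelled structures and Pouzet's conjecture}

The combinatorial core (Theorem~\ref{thm:comb}) concerns a hereditary class of
finite structures in a finite relational signature. We prove that \emph{if the
class has no long waves, or if it is well-quasi-ordered with two labels, then
it is well-quasi-ordered with labels from any wqo}. The implication from two
labels is a conjecture of Pouzet, going back to~\cite{Pou}. For graphs it
follows from recent work of Dumas and Lopez~\cite{DL} and of Duron,
M\"ahlmann and Toru\'nczyk~\cite{DMT}. Their proofs use clique-width and, in
the second paper, rank-width and the structure theory of monadically dependent
graphs. To our knowledge the conjecture was open for arbitrary signatures. Our
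proof does not rely on the graph case.

\subsection*{How to read the paper}

After Section~\ref{sec:prelim}, the paper divides into two tracks.
\begin{enumerate}[$\bullet$]
\item \emph{Verification track.} Section~\ref{sec:dich} states the two
theorems and derives the first from the second. The simulation of counter
machines is in the Appendix.
\item \emph{Combinatorial track.} Section~\ref{sec:tame} isolates two
finiteness properties and derives them from either hypothesis of
Theorem~\ref{thm:comb}. Section~\ref{sec:width} shows that they yield tree
decompositions of bounded width, and Section~\ref{sec:wqo} that they yield a
wqo.
\end{enumerate}
Section~\ref{sec:disc} discusses earlier work, the ideas we take from it, and
what remains open.

\section{Formal Preliminaries}\label{sec:prelim}

We use standard facts about ultraproducts and indiscernibles~\cite{CK}. A
pre-order is a \emph{wqo} if it has no \emph{bad} sequence, that is, no
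infinite sequence $p_0,p_1,\dots$ with $p_i\not\le p_j$ for all $i<j$. Finite
unions and products of wqos are wqos, and every infinite sequence in a wqo has
an infinite ascending subsequence.

\subsection{Array-based systems}

We follow~\cite{GR}. A theory is a signature together with a class of
structures, its models. It is \emph{locally finite} if the signature is finite
and, for each finite set of variables, there are effectively finitely many
terms up to equivalence. A signature is \emph{quasi-relational} if its
function symbols are constants.

\begin{assumption}
The theories $T_I$ and $T_E$, with signatures $\Sigma_I$ and $\Sigma_E$, are
locally finite and have decidable quantifier-free satisfiability problems. The
models of $T_I$ are closed under substructures.
\end{assumption}

The state of a system consists of an array $a$ from indexes to data and of
finitely many Boolean arrays, the \emph{flags}. (Several array variables are
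allowed in~\cite{GR}. If $T_E$ is the theory of a one-element structure, we
obtain the systems over all enumerated data-types.) A \emph{safety problem}
consists of an initial formula, which is universal over indexes, an unsafe
formula, which is existential over indexes, and finitely many transitions. A
transition chooses indexes $\ui$ satisfying a quantifier-free guard. It then
updates the arrays at every index $j$ by a case-defined function of $\ui$, $j$
and the values stored there. The problem is \emph{safe} if no run leads from
an initial state to an unsafe one. A \emph{safety invariant} is a universal
formula that holds initially, is preserved by the transitions, and contradicts
the unsafe formula.

A \emph{configuration} consists of a finite model $s_I$ of $T_I$, a map $s$
from $s_I$ to a model of $T_E$, and values for the flags. We write $s_E$ for
the substructure generated by the image of $s$. We put $s\le s'$ if there are
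embeddings $\mu:s_I\to s'_I$ and $\nu:s_E\to s'_E$ such that
$\nu\circ s=s'\circ\mu$ and $\mu$ preserves the flags. We need the following
facts from~\cite[Sections 3.2, 4.3 and 5.1]{GR}.
\begin{enumerate}[(F1)]
\item It is decidable whether a given formula is a safety invariant, and
whether there is an unsafe run of a given length. If there is an unsafe run,
there is one with finitely many indexes.
\item If the pre-order on configurations is a wqo, then $\BReach$ terminates.
\item If $\BReach$ terminates on a safe problem, then that problem has a
safety invariant. A problem with a safety invariant is safe.
\end{enumerate}

\subsection{Labels and waves}

Let $\sigma$ be a finite relational signature with arities at most $r$, where
$r\ge2$. \textbf{From now on, $\cC$ is a hereditary class of finite
$\sigma$-structures}, that is, a class closed under isomorphism and induced
substructures. For a pre-order $\Lambda$, we say that $\cC$ is
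\emph{$\Lambda$-wqo} if its members, with elements labelled in $\Lambda$, form
a wqo under the embeddings that do not decrease labels. It is \emph{$2$-wqo}
if this holds for two incomparable labels.

\begin{definition}
A \emph{rule} is an existential formula $\Phi(y)$ built from $\sigma$,
finitely many additional unary predicates (\emph{marks}), and a unary
predicate $X$ that occurs only positively. In a marked structure it defines a
monotone operator on sets. The \emph{wave} starting at $X_0$ is the sequence
given by $X_{t+1}=\Phi(X_t)$. The \emph{arrival time} of $y$ is the least $t$,
if any, with $y\in X_t$. The class $\cC$ \emph{has long waves} if, for some
rule, the arrival times in marked members of $\cC$ are unbounded.
\end{definition}

An embedding that preserves the marks and $X_0$ cannot increase arrival times.

\paragraph{Notational conventions.}
The universe of the structure under discussion is $V$. Underlined letters
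denote finite tuples, and a tuple is \emph{short} if its length is at most
$r$. The word \emph{type} always means atomic type. We write
$\ux\equiv_B\ux'$, and call the tuples \emph{equivalent over $B$}, if they
have the same length and satisfy the same atomic formulae, including
equalities, with parameters in $B$. This can be tested on short subtuples. We
omit $B$ when it is empty. We fix a non-decreasing function $\theta$ such that
short tuples have at most $\theta(g)$ types over any $g$ parameters. A set
used as a tuple carries a fixed enumeration. Increasing maps are strictly
increasing.

\section{Termination: a dichotomy}\label{sec:dich}

In the following theorem the two theories are fixed, and safety problems may
use any number of flags.

\begin{theorem}\label{thm:main}
The following conditions are equivalent:
\begin{enumerate}[\rm(i)]
\item the configurations with two flags form a wqo;
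\item for every $k$, the configurations with $k$ flags form a wqo;
\item $\BReach$ terminates on every safety problem;
\item every safe problem has a safety invariant;
\item safety is decidable.
\end{enumerate}
If $\Sigma_I$ is quasi-relational, one flag suffices in {\rm(i)}.
\end{theorem}

\begin{example}
The last flag cannot be dropped. Let the models of $T_I$ be the disjoint
unions of finite paths, and let the data be trivial. Without flags the
configurations form a wqo, by Higman's Lemma. Paths with flagged endpoints
form an antichain, so safety is undecidable.
\end{example}

We derive Theorem~\ref{thm:main} from the next result, whose proof occupies
Sections~\ref{sec:tame}--\ref{sec:wqo}.

\begin{theorem}\label{thm:comb}
For a hereditary class $\cC$ of finite structures in a finite relational
signature, the following conditions are equivalent:
\begin{enumerate}[\rm(a)]
\item $\cC$ is $2$-wqo;
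\item $\cC$ is $\Lambda$-wqo for every wqo $\Lambda$;
\item $\cC$ has no long waves.
\end{enumerate}
\end{theorem}

To connect the two settings, fix $r\ge2$. Let $\sigma$ have one symbol for
each $\Sigma_I$-atom in $i_1,\dots,i_r$ and for each $\Sigma_E$-atom in
$a[i_1],\dots,a[i_r]$, up to equivalence. This signature is finite by local
finiteness. Every configuration induces a $\sigma$-structure on its indexes.
Let $\cC_r$ be the class of induced substructures of these structures.

\begin{proposition}\label{prop:undec}
If $\cC_r$ has long waves, then safety is undecidable.
\end{proposition}

The proof is given in the Appendix.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The implication (ii)$\Rightarrow$(i) is trivial, and
(ii)$\Rightarrow$(iii)$\Rightarrow$(iv) follow from (F2) and (F3). For
(iv)$\Rightarrow$(v), search in parallel for an unsafe run and for a safety
invariant, using (F1). It remains to derive (ii) from each of (i) and (v).

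Let $w\ge2$ bound the arities in $\Sigma_I$ and $\Sigma_E$. Say that
$m\ge1$ \emph{bounds generation} if, in every configuration, each element of
$s_E$ is generated by at most $m$ values of $s$. Take $r=m(w+1)$ if such an
$m$ exists, and $r=w+1$ otherwise.

Condition (i) implies that $\cC_r$ is $2$-wqo: one flag selects the
substructure and the other carries the labels. If $\Sigma_I$ is
quasi-relational, the first flag is not needed. Indeed, we can restrict each
configuration to the selected indexes and the constants, and pass to a
subsequence in which the same constants are selected. By
Theorem~\ref{thm:comb} and Proposition~\ref{prop:undec}, each of (i) and (v)
therefore implies that $\cC_r$ has no long waves.

It follows that some $m$ bounds generation. Otherwise there are configurations
with an element $y\in s_E$ that needs arbitrarily many generators. Then $T_I$
has arbitrarily large finite models, so all the elements of such an $s_E$ can
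be stored in one array. Start from the indexes holding the original
generators, and repeatedly add those whose value is obtained from the current
values by applying one function symbol. If an index holding $y$ arrives at
time $t$, then $y$ needs at most $w^t$ generators. So there are long waves, a
contradiction.

Now any $\sigma$-embedding $\mu:s_I\to s'_I$ is a $\Sigma_I$-embedding. It
also induces a $\Sigma_E$-embedding $t(s(\ui))\mapsto t(s'(\mu\ui))$, where
$t$ ranges over terms with at most $m$ variables, because the atoms to be
checked involve at most $r$ indexes. Hence (ii) follows from condition (b) of
Theorem~\ref{thm:comb}.
\end{proof}

\section{Two Finiteness Properties}\label{sec:tame}

\subsection{Modules}

Let $G\subseteq V$ be finite. For $X'\subseteq X\subseteq V$, write
$X'\sqsubseteq_G X$ if tuples in $X'$ that are equivalent over $G$ are also
equivalent over $G\cup(V\setminus X)$.

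\begin{definition}
A set $X$ is a \emph{$G$-module} if $X\sqsubseteq_G X$. It has \emph{order at
most $g$} if it is a $G$-module for some $G$ with $|G|\le g$. A set $Z$ is
\emph{$G$-dense} in $Y$ if every short tuple in $Y$ is equivalent over $G$ to
a tuple in $Y\cap Z$.
\end{definition}

Parameters lying in $X$ can be appended to both tuples. Hence, in the
definition of a module, it is enough to require equivalence over
$V\setminus X$ for tuples of all lengths. For the same reason a $G$-module is
a $G'$-module for every finite $G'\supseteq G$.

\begin{lemma}\label{lem:mod}
Let $Y$ be a $G$-module.
\begin{enumerate}[\rm(i)]
\item $V\setminus Y$ has order at most $r\theta(|G|)$.
\item If $Z$ is a $G$-module that is $G$-dense in $Y$, then $Y\cup Z$ is a
$G$-module.
\item If $V\setminus Z$ is $G$-dense in $Y$, then tuples in $Z\setminus Y$
that are equivalent over $V\setminus Z$ are equivalent over
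$V\setminus(Z\setminus Y)$. In particular, if $Z$ is a $G'$-module, so is
$Z\setminus Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
In any tuple, the entries lying in $Y$ can be replaced by a tuple in $Y$ that
is equivalent over $G$. This does not change the type over
$G\cup(V\setminus Y)$. For (i), choose $W\subseteq Y$ that is $G$-dense in
$Y$, with $|W|\le r\theta(|G|)$. Parameters in $Y$ can be replaced by
parameters in $W$, so $V\setminus Y$ is a $W$-module. For (ii), the
replacement moves two given short tuples from $Y\cup Z$ into $Z$. For (iii),
it moves the parameters of an atomic formula from $V\setminus(Z\setminus Y)$
into $V\setminus Z$.
\end{proof}

Modules are the fixed points of a rule. Let $\Gamma_G(X)$ be obtained from $X$
as follows. For all short tuples $\ux\equiv_G\ux'$ in $X$, add every set $D$
that is minimal with $\ux\not\equiv_{G\cup D}\ux'$. Such a set has fewer than
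$r$ elements. Once the elements of $G$ are marked, $\Gamma_G$ is given by a
rule depending only on $|G|$. We observe:
\begin{equation}\label{eq:gap}
\text{if $X'\sqsubseteq_G X$, $\ \ux,\ux'$ lie in $X'$, and $D$ avoids
$X\setminus X'$, then $D\subseteq X'$.}
\end{equation}
Indeed, if $D_0=D\cap X'$ were a proper subset of $D$, minimality would give
$\ux D_0\equiv_G\ux'D_0$. Then $\ux$ and $\ux'$ would be equivalent over
$G\cup D_0\cup(V\setminus X)$, which contains $G\cup D$.

By \eqref{eq:gap}, a $G$-module is a fixed point of $\Gamma_G$, and the
converse is clear. So $G$-modules are closed under intersection. By
Lemma~\ref{lem:mod}(i), a Boolean combination of boundedly many sets of
bounded order has bounded order. Our first finiteness property is the
following.
\begin{enumerate}[(P1)]
\item For every $g$ there is $N$ such that, in every member of $\cC$, the set
$\Gamma_G^N(X)$ is a $G$-module whenever $|G|,|X|\le g$.
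\end{enumerate}

\begin{lemma}\label{lem:interp}
Assume {\rm(P1)}. For every $g$ there is $L$ such that the following holds in
every member of $\cC$. If $|G|\le g$, if
$X_L\sqsubseteq_G\dots\sqsubseteq_G X_0$, and if $X_L$ is $G$-dense in $X_0$,
then there is a $G$-module $Y$ with $X_L\subseteq Y\subseteq X_0$.
\end{lemma}
\begin{proof}
Take $N$ from (P1) for $g+r\theta(g)+1$, and let $L=rN$. A set with fewer than
$r$ elements avoids one of the $r$ layers $X_l\setminus X_{l+1}$,
$i\le l<i+r$. So \eqref{eq:gap} gives $\Gamma_G(X_{i+r})\subseteq X_i$. Choose
$W\subseteq X_L$ that is $G$-dense in $X_0$, with $|W|\le r\theta(g)$. For
$x\in X_L$, the set $\Gamma_G^N(W\cup\{x\})$ is a $G$-module inside $X_0$. All
these modules contain $W$, so their union is a $G$-module by
Lemma~\ref{lem:mod}(ii).
\end{proof}

\subsection{Tables}

\begin{definition}
A \emph{table} is a family $(p^i)_{p\in P,\,i\in\Q}$ of elements of a
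structure whose finite substructures belong to $\cC$, such that applying an
increasing map $\Q\to\Q$ to the superscripts never changes the type of a
tuple. We call $p^i$ the \emph{entry} in \emph{column} $p$ and \emph{row} $i$,
and we identify columns with the same entries.
\end{definition}

A column is either constant, or its entries differ from each other and from
all other entries. Let $\I=(0,1)\cap\Q$, and let $H$ be the set of entries in
rows outside $\I$. These serve as parameters. For $U\subseteq P$, we write
$U^i$ for the entries of $U$ in row $i$, and $U\times\I$ for its entries in
the rows of $\I$. Given a subinterval of $\I$ and finitely many rows outside
it, some increasing map keeps the subinterval in $\I$ and sends those rows
outside $\I$. We call this \emph{pushing the rows out}.

\begin{definition}
Disjoint sets of columns $U,U'$ are \emph{independent}, written $U\perp U'$,
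if the type of $U^iU'^j$ over $H$ is the same for all $i,j\in\I$. A finite set
of columns is \emph{connected} if it has no partition into two non-empty
independent parts. Two columns are \emph{adjacent} if they belong to a
connected set with at most $r$ elements. \emph{Distances} and
\emph{components} refer to this graph.
\end{definition}

Independence passes to subsets, so the union of two overlapping connected sets
is connected. Constant columns are isolated. Every failure of independence is
witnessed by at most $r$ parameters from $H$.

\begin{lemma}\label{lem:table}
Let $U,U'$ be disjoint sets of columns.
\begin{enumerate}[\rm(i)]
\item Suppose $U\perp U'$. Let $J\subseteq\I$ be an open interval, and
consider a tuple whose entries with rows in $J$ all lie in columns of
$U\cup U'$. Moving those that lie in $U$ by an increasing map $J\to J$ does
not change the type of the tuple.
\item If $U\perp U'$, then tuples in $U\times\I$ that are equivalent over $H$
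are equivalent over $H\cup(U'\times\I)$.
\item If no column of $U$ is adjacent to a column of $U'$, then $U\perp U'$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The move is a composition of elementary moves. In each, the $U$-entries of
one row move inside an interval where the only other entries of the tuple are
$U'$-entries of a single row. Push the remaining rows out and apply the
definition.

(ii) By (i), parameters in $U'\times\I$ can be moved above all the rows of the
two tuples. They can then be pushed out into $H$.

(iii) Otherwise, choose $E\subseteq U\cup U'$ minimal such that $E\cap U$ and
$E\cap U'$ are not independent. Then $|E|\le r$ and $E$ meets both sets, so
$E$ is not connected. Write $E=E_1\cup E_2$ with non-empty parts
$E_1\perp E_2$. By minimality, the type of $(E_l\cap U)^i(E_l\cap U')^j$ over
$H$ does not depend on $i,j$, for $l=1,2$. By (ii), we may change $i,j$ first
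in the part from $E_1$ and then in the part from $E_2$, without changing the
joint type over $H$. This is a contradiction.
\end{proof}

Our second finiteness property is the following.
\begin{enumerate}[(P2)]
\item There is $d$ such that, in every table, any two columns of the same
component are at distance at most $d$.
\end{enumerate}
We call $\cC$ \emph{tame} if it satisfies (P1) and (P2).

A \emph{ladder of length $n$} is a shortest path $x_0,\dots,x_n$ in a table,
together with connected sets $E_t\ni x_{t-1},x_t$ of size at most $r$, for
$1\le t\le n$. If (P2) fails, there are ladders of every length. The columns
of $E_t$ are at distance $t-1$ or $t$ from $x_0$. Therefore
$E_t\perp\bigcup_{|s-t|\ge3}E_s$, and a ball of radius $\rho$ contains at most
$r(2\rho+2)$ columns of the ladder.

\subsection{Tameness from the absence of long waves}

\begin{proposition}\label{prop:waves}
If $\cC$ has no long waves, then it is tame.
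\end{proposition}
\begin{proof}
Property (P1) holds because $\Gamma_G$ is given by a rule. Suppose that there
are ladders of every length. We construct a wave that follows them.

\emph{One step.} Let $E$ be connected with $2\le|E|\le r$, let $x\in E$, and
let $i<i'$ be rows in $\I$. Let $\uw$ list the entries of $E$ in the rows
$i,i'$ and in $2r+2$ further rows between them. For each non-empty
$S\subsetneq E$, fix a minimal set $N(S)\subseteq E\setminus S$ that is not
independent of $S$. Let $\uh$ list parameters from $H$ witnessing all these
dependences. The length of $\uw\,\uh$ is bounded in terms of $r$.

Let $F\perp E$, and suppose that $\uw'\uh'\equiv\uw\,\uh$, where $\uh'$ lies
in $H$ and each entry of $\uw'$ either lies in $F\times\I$ or is \emph{kept},
meaning that it equals the corresponding entry of $\uw$. We claim that there
are rows $j<j'$, not depending on $F$ or $\uw'\uh'$, such that $E^j$ and
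$E^{j'}$ are kept whenever $x^i$ and $x^{i'}$ are.

Write $N=N(S)$. If $S^k$ and $S^{k'}$ are kept and are not equivalent over
$N^l\uh$, then $N^l$ is kept. To see this, let $N_0^l$ be the kept part of
$N^l$, and suppose $N_0\ne N$. Then $S\perp N_0$, so
$S^kN_0^l\equiv_H S^{k'}N_0^l$. By Lemma~\ref{lem:table}(ii) these tuples are
equivalent over $H\cup(F\times\I)$. This set contains $\uh'$ and the entries
that replace the rest of $N^l$, which contradicts $\uw'\uh'\equiv\uw\,\uh$.

Let $\alpha,\beta,\gamma$ be the types of $S^kN^l$ over $\uh$ for $k<l$, $k=l$
and $k>l$. They are not all equal, so we obtain the following.
\begin{enumerate}[(1)]
\item If $S$ is kept in rows $k<l<k'$, then $N$ is kept in row $l$.
\item If $\alpha=\gamma$ and $S$ is kept in rows $i,i'$, then so is $N$.
\item If $\alpha\ne\gamma$ and $S$ is kept in rows $i,i'$, then $N$ is kept in
all the intermediate rows.
\end{enumerate}
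Start with $S=\{x\}$ and enlarge $S$ by (2) as long as possible. If we reach
$E$, take $(j,j')=(i,i')$. Otherwise (3) gives a non-empty set that is kept in
the $2r+2$ intermediate rows. At most $r-1$ applications of (1), each giving
up the first and last row, then show that $E$ is kept in the two middle rows.
This proves the claim.

\emph{The wave.} Given a ladder, choose rows $i_0<i'_0$ in $\I$. For
$t=1,\dots,n$, apply the construction to $E_t$, $x_{t-1}$ and the rows
$i_{t-1}<i'_{t-1}$. We get tuples $\uw_t,\uh_t$ and rows $i_t<i'_t$. The sets
$X_t=\{x_t^{i_t},x_t^{i'_t}\}$ are pairwise disjoint. The entries of all the
$\uw_t\uh_t$ form a member of $\cC$, which we mark as follows.

One mark covers the entries of all the $\uh_t$. The $l$-th entry of $\uw_t$
gets the mark $(t\bmod3,\,l)$. The \emph{instruction} $\iota_t$ consists of
$t\bmod3$, the type of $\uw_t\uh_t$, and the positions in $\uw_t$ of the
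elements of $X_{t-1}$ (inputs) and of $X_t$ (outputs). The two elements of
$X_{t-1}$ get the marks $(\iota_t,1)$ and $(\iota_t,2)$. The number of
possible marks is bounded independently of $n$.

Let $\Phi(y)$ say that, for some instruction, there is a tuple $\uw'\uh'$ with
the prescribed type and marks, whose inputs belong to $X$ and which has $y$ as
an output. When $X=X_{t-1}$, only $\iota_t$ applies and the inputs are kept.
Every other entry of $\uw'$ is kept or comes from some $E_s$ with
$|s-t|\ge3$. The claim gives $\Phi(X_{t-1})=X_t$. So the elements of $X_n$
arrive at time $n$, and $\cC$ has long waves.
\end{proof}

\subsection{Tameness from two labels}

\begin{proposition}\label{prop:two}
If $\cC$ is $2$-wqo, then it is tame.
\end{proposition}
\begin{proof}
\emph{Distinguished tuples.} Consider an infinite sequence of members of
$\cC$, each with a distinguished tuple of bounded length. We show that some
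member embeds in a later one, tuple onto tuple. We may assume that the tuples
have the same length and equality pattern. Label their entries by one label
and all other elements by the other, and extract an infinite chain of
embeddings. Two of the composites starting at the first member induce the same
permutation of the tuple, and the embedding between their targets is as
required.

If (P1) failed, we could distinguish $G$, $X$ and an element $y$ in a sequence
of structures where the arrival times of $y$ under $\Gamma_G$ increase
strictly. No embedding as above could exist. So (P1) holds. Suppose now that
there are ladders of every length.

\emph{Propagation.} For a ladder of length $n$, let $P=\bigcup_tE_t$. This set
is connected and has at most $rn$ columns. A \emph{fragment} of the ladder
consists of the entries of $P$ in $R(n)$ rows of $\I$, together with a tuple
$\uh$ from $H$ witnessing the connectedness of $P$. The length of $\uh$ is
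bounded in terms of $n$, and $R(n)$ is taken large enough for the pigeonhole
arguments below. Let $\varphi$ embed this fragment in a fragment of another
ladder, whose data we write with primes. We claim:
\begin{quote}
Suppose that, on a set $J$ of rows, some column of $P$ is mapped into
$\{p'\}\times\I$ for a single $p'\in P'$. If $J$ is large enough in terms of
$n$ and $m$, then it contains $m$ rows on which every column $q\in P$ is
mapped into $\{q'\}\times\I$ for a single $q'\in P'$, at distance at most $rn$
from $p'$.
\end{quote}
We add one column at a time. Suppose that the columns of $S\subsetneq P$ are
mapped in this way on $J$, into a set $S'$ of columns. Let $F'$ consist of the
columns of $P'$ at distance at least $2$ from $S'$, so that $S'\perp F'$.
Shrink $J$ so that the rows of $\varphi(S^j)$, together with those of
$\varphi(\uh)$, have the same order type for all $j\in J$. By injectivity,
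$\varphi(S^j)$ then uses no row of $\varphi(\uh)$. Apply
Lemma~\ref{lem:table}(i) in each interval into which the rows of
$\varphi(\uh)$ cut $\I$. It shows that the tuples $\varphi(S^j)$, $j\in J$,
are all equivalent over $\varphi(\uh)\cup H'\cup(F'\times\I)$.

On the other hand, for $j^-<j<j^+$ in $J$, the tuples $S^{j^-},S^j,S^{j^+}$
are not all equivalent over $(P\setminus S)^j\uh$. Hence, for some
$q\notin S$, the entry $\varphi(q^j)$ lies in a row of $\I$ and in a column at
distance at most $1$ from $S'$. The number of possibilities for $q$ and for
this column is bounded in terms of $n$. The pigeonhole principle completes the
step and proves the claim.

Call a ladder \emph{symmetric} if $P^iP^j\equiv_HP^jP^i$ for $i,j\in\I$. In
that case every permutation of $\I$ preserves types over $H$ of tuples in
$P\times\I$: decompose it into adjacent transpositions and push the other rows
out.

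\emph{Case 1: for some $n_1$, no ladder of length $n_1$ is symmetric.} In a
ladder of length $n>2n_1$, let $U$ and $U_*$ be the unions of the first and of
the last $n_1$ sets $E_t$. Choose rows $i<i'$ in $\I$ enclosing the rows of
the fragment. Add to the fragment a distinguished tuple consisting of
$U^i,U^{i'},U_*^i,U_*^{i'}$ and parameters $\ug$ witnessing the two
asymmetries. Pass to ladders for which these parts have the same lengths, and
let the lengths of the ladders grow fast enough. We obtain an embedding
$\varphi$ from length $n$ to length $n'>rn+2n_1+2$ that respects the
distinguished tuples.

For each row $j$ between $i$ and $i'$, the tuples $U^i$ and $U^{i'}$ are not
equivalent over $U^j\ug$. Their images are two rows of $U'$. By
Lemma~\ref{lem:table}, some entry of $\varphi(U^j)$ therefore lies in a column
at distance at most $1$ from $U'$. The same holds for $U_*$. By the pigeonhole
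principle and propagation, there is a row $j$ such that all of $\varphi(P^j)$
lies within distance $rn+1$ of $U'$. But one entry of $\varphi(P^j)$ lies
within distance $1$ of $U'_*$, and $U',U'_*$ are at distance at least
$n'-2n_1$. This is a contradiction.

\emph{Case 2: there are symmetric ladders of every length.} Label the entries
of $x_0$ and $x_n$ by one label and all other elements by the other. We obtain
a label-preserving embedding $\varphi$ between fragments of symmetric ladders
of lengths $n$ and $n'>rn$. On at least half of the rows, $x_0$ is mapped into
the same end column of the target. By propagation, there is a large set $J$ of
rows on which every column is mapped into a single column, and on which $x_n$
is mapped into the same end column as $x_0$. We may also assume that the rows
of $\varphi(P^j)$ have the same order type for all $j\in J$.

Let $f(j)$ be the row of $\varphi(x_0^j)$, and let $S$ be the set of columns
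$q$ for which $\varphi(q^j)$ lies in row $f(j)$. Then $x_0\in S$, and
$x_n\notin S$ by injectivity. Choose $j\in J$ such that $\varphi(\uh)$ does
not use row $f(j)$. Choose $k\in J$ such that $\varphi(P^j\uh)$ does not use
row $f(k)$. Exchanging these two rows of the target shows that $S^j$ and $S^k$
are equivalent over $(P\setminus S)^j\uh$. Since the source is symmetric, the
type of $S^l(P\setminus S)^j$ over $\uh$ is then the same for $l<j$, $l=j$ and
$l>j$. This contradicts the choice of $\uh$.
\end{proof}

\section{Tree Decompositions}\label{sec:width}

\textbf{In this section and the next, $\cC$ is tame}, except in the final
proof of Theorem~\ref{thm:comb}.

\subsection{Counting types}

\begin{lemma}\label{lem:types}
Let $K$ be a component of a table and let $i\in\I$. The short tuples in $K^i$
have finitely many types over $H$.
\end{lemma}
\begin{proof}
Suppose not, and fix $a\in K$; this column is not constant. Split an infinite
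set of types by an atomic formula, choose a type on one side so that the other
side is infinite, and repeat on that side. After passing to a subsequence, we
get an atomic formula $\psi$, short tuples $\ux_n$ of columns of $K$, and
tuples $\ug_n$ in $H$ such that
\begin{equation}\label{eq:split}
\psi(\ux_n^i,\ug_n)\text{ and }\psi(\ux_{n'}^i,\ug_n)
\text{ have different truth values whenever }n<n'.
\end{equation}
By (P2), $a$ and $\ux_n$ lie in a connected set of bounded size. Enumerate it
as $\ub_n$, and let $\uh_n$ be a tuple of bounded length in $H$ witnessing its
connectedness. We may assume that lengths and equality patterns, and the
positions of $a$ and $\ux_n$ in $\ub_n$, do not depend on $n$.

\emph{A grid.} Consider the tuples $\ub_n^i\ug_n\uh_n$, for $i\in\I$ and
$n\in\mathbb N$, and let $\Pi$ be their common set of positions. Types are
invariant under increasing maps on the index $i$. By Ramsey's Theorem, they
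are also invariant under increasing maps on $n$, after passing to a
subsequence. So there is a structure with elements $p(i,j)$, for $p\in\Pi$ and
$i,j\in\Q$, that realizes the same finite patterns. Its finite substructures
belong to $\cC$, and the type of a tuple depends only on its positions and on
the order types of its first and of its second indexes. The element $a(i,j)$
does not depend on $j$. The entries of $\ug$ and $\uh$ do not depend on $i$.

Identify $\Q$ with the lexicographic product $\Q\times\Q$. Let $\Delta$ be the
table with columns $(p,i,j)$ whose entry in row $m$ is $p((m,i),(m,j))$.
Automorphisms of $\Q$ acting on $i$ or on $j$ are symmetries of $\Delta$.
Hence the union of the components of the columns $(a,i,j)$ has the form
$\Pi_1\times\Q\times\Q$. It is independent of the remaining columns. Let $\uu$
and $\uv$ be tuples of the grid with positions in $\Pi_1$ and outside $\Pi_1$,
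respectively. We can place both in one row of $\Delta$ and then move $\uv$ to
a higher row. Thus
\begin{equation}\label{eq:free}
\text{the type of $\uu\,\uv$ depends only on the separate index patterns of
$\uu$ and of $\uv$.}
\end{equation}

All positions of $\ub$ belong to $\Pi_1$. Otherwise $\Pi_1$ splits them into
non-empty parts $U$ and $U'$. For $i,i'>i_0$, the type of
$U(i,j)\,U'(i',j)\,\uh(i_0,j)$ would not depend on $i,i'$, by
\eqref{eq:free}, contrary to the choice of $\uh$. In particular the positions
of $\ux$ belong to $\Pi_1$. By \eqref{eq:split} and \eqref{eq:free}, so does
some position $g$ of $\ug$. Consequently, some columns $(a,i_1,j_1)$ and
$(g,i_2,j_2)$ lie in the same component of $\Delta$.

\emph{A staircase.} Now identify $\Q$ with the lexicographic product
$\Q\times\Q\times\Q$. Form a table from blocks numbered $0,\dots,2n$. Block
$2s$ corresponds to the pair $(s,s)$, and block $2s+1$ to the pair $(s+1,s)$.
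The block corresponding to $(s,s')$ has columns with entries
$p((s,m,i),(s',m,j))$ in row $m$, and is a copy of $\Delta$. Its column
$(a,i_1,j_1)$ depends only on $s$, and its column $(g,i_2,j_2)$ only on $s'$.
So these columns, over all blocks, lie in one component.

Assign to each column a block in which it occurs, assigning blocks $0$ and
$2n$ to their own (distinct) columns $(a,i_1,j_1)$. The columns of the blocks
up to $b$ are independent of those of the blocks from $b+2$ onwards, because
the order between their indexes is decided by $s$ and $s'$ and not by $m$.
Hence adjacent columns are assigned blocks at most $r-1$ apart. Our component
therefore has diameter at least $2n/(r-1)$, which contradicts (P2) for large
$n$.
\end{proof}

\subsection{Separation}

A \emph{$g$-cut} is a set $Z$ such that both $Z$ and $V\setminus Z$ have order
at most $g$.

\begin{lemma}\label{lem:sep}
For every function $t:\mathbb N\to\mathbb N$ there is $n$ with the following
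property. Given $n$ pairwise disjoint non-empty sets of size at most $r$ in a
member of $\cC$, there are $g\le n$ and a $g$-cut with at least $t(g)$ of
these sets on each side.
\end{lemma}
\begin{proof}
Suppose that $A_n$ is a counterexample for each $n$, and enumerate its sets as
$r$-tuples. Add Skolem functions. By Ramsey's Theorem and compactness, there
is a Skolem hull $M$ of an indiscernible sequence $(\uc_s)$, indexed by
$\Q+(\Q\times\Q)+\Q$, with the following property. Every first-order formula
true of an increasing sequence of the $\uc_s$ is true of some of the given
tuples, in increasing order, in $A_n$ for infinitely many $n$. In particular,
the $\uc_s$ are pairwise disjoint and the finite substructures of $M$ belong
to $\cC$.

Let $H_0$ be the hull of the tuples indexed by the two outer copies of $\Q$.
Let $M_m\preceq M$ be the hull of $H_0$ and the tuples $\uc_{(m,q)}$,
$q\in\Q$. The natural isomorphisms between the $M_m$ make them the rows of a
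table, with $H_0\subseteq H$. Fix $m\in\I$, and let $K$ be the union of the
components of the columns through the entries of the $\uc_{(m,q)}$. These
columns are not constant, so $K^m$ is disjoint from $H$.

The short tuples in $K^m$ have finitely many types over $H$. Indeed, an
automorphism of $\Q$ acting on $q$ permutes the components. It preserves types
over $H$ in row $m$, since it can be applied to that row alone. So, by
Lemma~\ref{lem:types}, the tuples within single components of $K$ have
finitely many types altogether. A general tuple splits into parts lying in
different components. By Lemma~\ref{lem:table}(ii), we may move these parts to
distinct rows of $\I$ without changing the type over $H$. Pushing rows out
then shows that this type is determined by the types of the parts.

Choose representatives of these types and a finite $G\subseteq H$ that
distinguishes them. We may assume $G\subseteq H_0$. To achieve this, move the
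finitely many indexes $(m',q)$ with $m'\notin\I$ used by $G$ into the outer
copies of $\Q$, preserving order and fixing all other indexes used by $G$ or
by the representatives. Now tuples in $K^m$ that are equivalent over $G$ are
equivalent over $H$. By Lemma~\ref{lem:table}, $K^m$ is a $G$-module of $M_m$.

Let $g=\max(|G|,r\theta(|G|))$. Let $X$ be the union of $t(g)$ tuples
$\uc_{(m,q)}$, and let $N$ be given by (P1) for $\max(|G|,r\,t(g))$. Computed
in $M_m$, the set $\Gamma_G^N(X)$ is contained in $K^m$. So it avoids any
$t(g)$ tuples indexed by the first copy of $\Q$. The existence of such a $G$
is a first-order property of these $2t(g)$ tuples, and so it holds in some
$A_n$ with $n\ge g$. There $\Gamma_G^N(X)$ is a $G$-module, hence a $g$-cut, a
contradiction.
\end{proof}

\subsection{Bounded width}

\begin{proposition}\label{prop:width}
There is $K$ such that the universe of every non-empty member of $\cC$ can be
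split recursively into two parts, down to singletons, so that all the sets
that occur have order at most $K$.
\end{proposition}
\begin{proof}
It suffices to find $k$ and $p$ such that, in every member of $\cC$, every set
of order at most $k+1$ can be partitioned into at most $p$ sets of order at
most $k$. Indeed, $V$ and the singletons have order $0$. If $X$ has order at
most $k$ and $x\in X$, then $X\setminus\{x\}$ has order at most $k+1$. So we
can split off $x$, partition the rest, and continue. The unions of parts
needed to make the splitting binary have bounded order.

Consider any ultraproduct of members of $\cC$, and the Boolean algebra of its
internal sets of finite order. Lemmas~\ref{lem:interp} and~\ref{lem:sep} hold
for internal sets by \L o\'s's Theorem. Let $\cU$ be an ultrafilter of this
algebra. A type of short tuples over a finite set $G$ is \emph{persistent} if
it is realized in every member of $\cU$. For each $G$, some member of $\cU$
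realizes only persistent types over $G$. For $G\subseteq G'$, restriction maps
the persistent types over $G'$ onto those over $G$.

\emph{Step 1: the number of persistent types over $G$ is at most a constant
$k_0$ depending only on $\cC$.} Take $n$ from Lemma~\ref{lem:sep} for
$t(g)=\theta(g+r)+1$. Suppose that there are very many persistent types. By
repeatedly splitting them and keeping the larger part, we find a long sequence
of persistent types $\tau_j$ and sets $D_j\subseteq G$, with $|D_j|\le r$,
such that $\tau_j$ and $\tau_{j'}$ differ over $D_j$ for $j<j'$. By the
Sunflower Lemma, we may assume that all pairwise intersections of the $D_j$
equal one set $D$. At most $\theta(r)$ of the $D_j$ equal $D$. So we may
assume that there are $n$ non-empty, pairwise disjoint sets $D_j\setminus D$.

Take a $g$-cut as in Lemma~\ref{lem:sep}. Its side $Z\in\cU$ is a $G'$-module
with $|G'|\le g$, and it avoids $t(g)$ of these sets. Realizations in $Z$ of
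the corresponding types $\tau_j$ are pairwise inequivalent over
$D\cup(V\setminus Z)$, hence over $D\cup G'$. This contradicts
$t(g)>\theta(g+r)$.

Put $k=rk_0^2$. Choose $G=G_\cU$ with the largest possible number of
persistent types. Keeping only enough parameters to distinguish them, we may
assume $|G|\le k$.

\emph{Step 2: every $X\in\cU$ contains a $G$-module $Y\in\cU$ that realizes
only persistent types over $G$.} Choose $X_0\subseteq X$ in $\cU$ realizing
only such types. Given $X_i\in\cU$, which is a $G_i$-module for some $G_i$,
choose $X_{i+1}\subseteq X_i$ in $\cU$ realizing only persistent types over
$G\cup G_i$. By maximality, each persistent type over $G$ has just one
persistent extension to $G\cup G_i$. Hence $X_{i+1}\sqsubseteq_G X_i$. Every
$X_i$ is $G$-dense in $X_0$, so Lemma~\ref{lem:interp} provides $Y$.

\emph{Step 3: every internal set $X$ of finite order has a finite partition
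into internal sets of order at most $k$.} Choose ultrafilters
$\cU_\alpha\ni X$ by transfinite recursion, with modules
$Y_\alpha\subseteq X$ given by Step 2. At each stage require
$Y_\beta\notin\cU_\alpha$ for all $\beta<\alpha$, and continue as long as
possible. At the end, every ultrafilter containing $X$ contains some
$Y_\alpha$. By compactness of the Stone space, finitely many of them cover
$X$. Call these $Y_1,\dots,Y_l$, in the order in which they were chosen.

For $i<j$, the set $Y_j\setminus Y_i$ belongs to $\cU_j$, so it is
$G_{\cU_j}$-dense in $Y_j$. Repeated use of Lemma~\ref{lem:mod}(iii) shows
that $Y_i\setminus(Y_{i+1}\cup\dots\cup Y_l)$ is a $G_{\cU_i}$-module. These
sets form the required partition.

Finally, if no $p$ worked for this $k$, an ultraproduct of counterexamples
would contradict Step 3.
\end{proof}

\section{Well-quasi-ordering}\label{sec:wqo}

\subsection{Coloured sets and trees}

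Fix a wqo $\Lambda$ and a finite set $\Omega$ of colours. A \emph{coloured
set} is a finite set with a labelling of its elements in $\Lambda$ and a
colouring of its short tuples in $\Omega$. Coloured sets are ordered by the
injections that preserve colours and do not decrease labels. A class of
coloured sets is \emph{closed} if it is closed under isomorphism, under
subsets, and under recolouring by maps $\Omega\to\Omega$. Closing a wqo class
under recolouring gives a wqo, since there are finitely many such maps.

Let $X$ be a subset of a $\Lambda$-labelled member of $\cC$ whose short tuples
have at most $|\Omega|$ types over $V\setminus X$. We write $[X]$ for any
coloured set obtained by naming these types with distinct colours. Membership
of $[X]$ in a closed class does not depend on the naming.

\begin{definition}
A \emph{tree} for $X$ is a finite rooted tree in which every internal node has
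two children, with the following data. Each node $u$ has a set $X_u$, possibly
empty, and a colouring $q_u$ of the short tuples in $X_u$. Each node $u$ other
than the root has a map $f_u:\Omega\to\Omega$. The set at the root is $X$, and
the set at an internal node is the disjoint union of the sets at its children.
We require:
\begin{enumerate}[(T1)]
\item $q_u(\ux)=q_u(\ux')$ implies $\ux\equiv_{V\setminus X_u}\ux'$;
\item $q_v(\ux)=f_u(q_u(\ux))$ if $v$ is the parent of $u$ and $\ux$ lies in
$X_u$.
\end{enumerate}
The tree is \emph{over} a closed class $\cA$ if $[X_u]\in\cA$ for every leaf
$u$.
\end{definition}

For $u$ strictly below $v$, let $f_{uv}$ be the composite of the maps on the
path from $u$ to $v$. Its \emph{rank} is the size of its image. A
\emph{$j$-tree} is a tree in which $f_{uv}$ has rank at least $j$ whenever $u$
is internal. We define the \emph{stations} of a $j$-tree from the top down.
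For a node $s$ other than the root, let $s^-$ be the nearest station strictly
above $s$, or the root if there is none. Then $s$ is a station if it is
internal and $f_{ss^-}$ has rank exactly $j$. In that case the map from $s^-$
to the root is injective on the image of $f_{ss^-}$, since otherwise the rank
would fall below $j$. Hence, for a station $s$,
\begin{equation}\label{eq:kernel}
\text{the root colour of a short tuple in $X_s$ determines its type over
$V\setminus X_{s^-}$.}
\end{equation}
A station $s$ is \emph{steady} if tuples in $X_s$ that are equivalent over
$V\setminus X$ are equivalent over $V\setminus X_{s^-}$. A $j$-tree is steady
if all its stations are.

Let $S\subseteq X$. Delete $X\setminus S$ from the ambient structure, and
restrict all sets and colourings. This turns a $j$-tree for $X$ over $\cA$
into a $j$-tree for $S$ over $\cA$, with the same stations, and it preserves
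steadiness. The new $[S]$ is the restriction of $[X]$. So every class of sets
$[X]$ considered below is closed under subsets. Once such a class is known to
be a wqo, its closure under recolouring can be used as a new class of leaves.

\subsection{The induction}

\begin{proposition}\label{prop:trees}
Let $1\le j\le|\Omega|+1$ and let $\cA$ be a closed wqo class. The coloured
sets $[X]$ such that $X$ has a $j$-tree over $\cA$ form a wqo.
\end{proposition}
\begin{proof}
We use downward induction on $j$, for all $\cA$ simultaneously. If
$j=|\Omega|+1$, only the root can be internal. When $X$ is the disjoint union
of $X_1$ and $X_2$, the colour of a tuple in $[X]$ is a function of the
positions lying in $X_1$ and of the colours of its two parts in $[X_1]$ and
$[X_2]$. There are finitely many such functions, and $\cA\times\cA$ is a wqo.
This proves the base case. Now let $j\le|\Omega|$.

\emph{Step 1: $j$-trees with at most $D$ stations on each branch.} Turning the
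topmost stations into leaves gives a $(j+1)$-tree. The subtrees at these
stations are $j$-trees with at most $D-1$ stations on each branch. So, for
every $D$ and every closed wqo class of leaves, the assertion follows by
induction on $D$.

\emph{Step 2: steady $j$-trees.} Suppose that the sets $[X]$ with steady
$j$-trees over $\cA$ admit a bad sequence. Choose one, $[X^0],[X^1],\dots$,
by making each term in turn as small as possible. The proper subsets of its
terms form a wqo, by the argument of Nash-Williams~\cite{NW}. Namely, a bad
sequence of such subsets has a tail that starts with a subset of $X^n$ and
uses no earlier term. Prefixing $[X^0],\dots,[X^{n-1}]$ to it contradicts
minimality. Let $\cA'$ consist of $\cA$ and of all recolourings of these
proper subsets. It is a closed wqo class.

Let $X$ be a term of the sequence. Choose a steady $j$-tree for $X$ over
$\cA'$ with as few nodes as possible. We bound the number of stations on its
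branches independently of $X$. By Step 1, this gives a contradiction.

Choose $G\subseteq V\setminus X$, with $|G|\le r|\Omega|^2$, such that
$\equiv_G$ and $\equiv_{V\setminus X}$ agree on tuples in $X$. Take $L$ from
Lemma~\ref{lem:interp} for this bound. Suppose that some branch has
$(L+1)(|\Omega|+1)$ stations. The set of types over $G$ realized by short
tuples in $X_s$ decreases along the branch, and it has at most $|\Omega|$
elements. So it is constant on some $L+1$ consecutive stations
$s_0,\dots,s_L$. Steadiness gives $X_{s_{i+1}}\sqsubseteq_G X_{s_i}$. Put
$s=s_L$. By Lemma~\ref{lem:interp}, there is a $G$-module $Y$ with
$X_s\subseteq Y\subseteq X_{s_0}$, and $X_s$ is $G$-dense in $Y$.

If $Y=X$, the subtree at $s_0$ is a smaller steady $j$-tree for $X$ over
$\cA'$. So $Y\ne X$. The relations $\equiv_G$, $\equiv_{V\setminus X}$ and
$\equiv_{V\setminus Y}$ agree on $Y$, and hence $[Y]\in\cA'$.

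We now build a smaller tree. Delete the nodes strictly below $s$. Replace
$X_u$ by $X_u\cup Y$ for the nodes $u$ on the path from $s$ to the root, and
by $X_u\setminus Y$ for all other nodes. Keep the maps $f_u$. For each short
tuple $\uy$ in $Y$, fix a tuple $\uy^*$ in $X_s$ with $\uy^*\equiv_G\uy$. For
a short tuple $\ux$ in $X$, let $\ux^*$ be obtained by replacing the subtuple
$\uy$ of its entries in $Y$ by $\uy^*$. The new colour of $\ux$ at $u$ is
$q_u(\ux^*)$. Condition (T2) is immediate.

If $u$ is on the path and $\ux$ lies in $X_u\cup Y$, then $\ux^*$ lies in
$X_u$ and is equivalent to $\ux$ over $V\setminus(X_u\cup Y)$, because $Y$ is
a $G$-module. This gives (T1) at $u$, and steadiness for the stations on the
path. If $u$ is off the path, then $\ux^*=\ux$ for tuples in $X_u\setminus Y$,
and $X_u$ is disjoint from $X_s$. By Lemma~\ref{lem:mod}(iii), equivalence
over $V\setminus X_u$ and equivalence over $V\setminus(X_u\setminus Y)$ agree
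on $X_u\setminus Y$. This gives (T1) at $u$, and it shows that
$[X_u\setminus Y]$ is a subset of $[X_u]$, so the leaves stay in $\cA'$. It
also gives steadiness for a station $v$ with $v^-$ off the path. If $v$ is off
the path and $v^-$ is on it, steadiness persists because $X_v$ has shrunk and
$X_{v^-}$ has grown. We have obtained a smaller steady $j$-tree for $X$ over
$\cA'$, a contradiction.

\emph{Step 3: arbitrary $j$-trees.} Turning the topmost unsteady stations into
leaves gives a steady tree. Repeat this in the subtrees at those stations,
each time with steadiness relative to the new root. By Step 2, it suffices to
show that a branch is cut at most $|\Omega|^2$ times.

Let $s_0$ be the root and let $s_1,s_2,\dots$ be the cuts on a branch. For
$l\ge1$, there are short tuples $\ux_l,\ux'_l$ in $X_{s_l}$ that are
equivalent over $V\setminus X_{s_{l-1}}$ but not over $V\setminus X_{s_l^-}$.
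Suppose that, for some $l<k$, the pairs $(\ux_l,\ux'_l)$ and $(\ux_k,\ux'_k)$
have the same colours at $s_0$. By \eqref{eq:kernel} and
$X_{s_{k-1}}\subseteq X_{s_l^-}$, we get
$\ux_l\equiv\ux_k\equiv\ux'_k\equiv\ux'_l$ over $V\setminus X_{s_l^-}$, which
is false. So the pairs of colours are distinct, and the bound follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comb}]
Clearly (b) implies (a). It also implies (c). Indeed, the marks, the set $X_0$
and a target element can be coded by finitely many labels, and structures with
strictly increasing arrival times would then form a bad sequence.

By Propositions~\ref{prop:waves} and~\ref{prop:two}, each of (a) and (c)
implies that $\cC$ is tame. Take $K$ from Proposition~\ref{prop:width} and let
$|\Omega|=\theta(K)$. In the splitting given by that proposition, let $q_u$
name the types over $V\setminus X_u$. These determine the types at the parent,
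which defines $f_u$ on the colours that occur; extend $f_u$ arbitrarily. We
obtain a $1$-tree for $V$ over the closed wqo class of coloured sets with at
most one element. By Proposition~\ref{prop:trees}, the sets $[V]$ form a wqo.
If we name the types over the empty set in the same way in all structures,
then the colour-preserving injections are embeddings. This proves (b).
\end{proof}

\section{Discussion}\label{sec:disc}

We have shown that the wqo condition of~\cite{GR} describes exactly the pairs
of theories for which safety is decidable. Whenever some algorithm decides all
safety problems over a given pair, backward reachability does so too. In the
remaining cases, invariant synthesis can still solve individual problems, but
no method based on universal invariants can prove all safe systems correct.

\subsection{Related work}

Termination through well-quasi-orders goes back to~\cite{ACJT}. Further
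sufficient conditions in the array-based setting appear in~\cite{CGGMR}.
Universal invariants are studied in~\cite{KBIRS,PISKS}; the latter paper
obtains decidable classes from wqos and also proves undecidability results.
These works treat particular classes of systems. The closest predecessor of
Theorem~\ref{thm:main} that we know is Lasota's dichotomy
conjecture~\cite{Las} for Petri nets with homogeneous data. It is known for
graphs, directed graphs and strongly homogeneous $3$-graphs~\cite{LP}. We need
no homogeneity and no restriction on arity, but our systems have global
updates, and the undecidability proof uses them.

The closest predecessors of Theorem~\ref{thm:comb} are~\cite{DL}
and~\cite{DMT}, which together prove the equivalence of (a) and (b) for
graphs. The route through bounded width was proposed in~\cite{DRT}. We owe
several ideas to~\cite{DMT}: the propagation argument in
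Proposition~\ref{prop:two} extends their treatment of layered patterns, and
Lemma~\ref{lem:sep} is a counterpart of their Separator Lemma. The plan of
cutting long branches at well-behaved sets, used in Section~\ref{sec:wqo}, is
that of~\cite{DL}. That paper also characterizes the $2$-wqo hereditary graph
classes of bounded clique-width as those that do not existentially transduce
all paths, which anticipates condition (c).

Tables and independence are quantifier-free analogues of tools from the theory
of monadic dependence~\cite{She,BL}. Proposition~\ref{prop:width} bounds a
parameter in the style of Blumensath's partition width~\cite{Blu}, and its
ultrafilters play the role of tangles~\cite{RS}. Stations come from
factorization forests~\cite{Sim,Col}. The rearrangement of trees in
Proposition~\ref{prop:trees} is modelled on that of~\cite{GGW}, with
Lemma~\ref{lem:mod} in place of submodularity. The loops in the Appendix use
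the stopping failures idea described in~\cite{GR}.

\subsection{Future work}

Three questions remain open here. First, when $\Sigma_I$ has proper function
symbols, we use two flags in Theorem~\ref{thm:main}(i), and we do not know
whether one is enough. Second, we do not settle Lasota's conjecture, which
would require a simulation without global updates. Third, we do not show that
a class with long waves existentially transduces all paths, so the conjecture
of Lopez to that effect (see~\cite{DL}) does not follow from our proof.

\appendix
\section{Omitted Proofs}

\subsection*{Undecidability from long waves}

\begin{proof}[Proof of Proposition~\ref{prop:undec}]
Let $\Phi(y)=\exists\uz\,\psi(y,\uz)$, with $\psi$ quantifier-free, be a rule
with unbounded arrival times on $\cC_r$. We store the marks, the set $X_0$ and
a target set $Y$ in flags that are never modified. The array $a$ is never
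modified either. A set $S$ of indexes \emph{succeeds} if the wave computed in
the substructure induced on $S$, starting at $X_0\cap S$, meets $Y$. Supersets
of a successful set succeed. If a set with $m$ elements succeeds, then the
wave in it, and in every superset, meets $Y$ within $2^m$ steps. Taking for
$Y$ a single element with a large arrival time, we find configurations with
arbitrarily large minimal successful sets.

\emph{Programs.} We describe a system as a non-deterministic program with
finite control and finitely many set variables. The set variables are flags,
and the control location is stored in flags that have the same value at all
indexes. One variable, $\Alive$, can only shrink. A step may choose finitely
many alive indexes satisfying a quantifier-free condition, and then redefine
the set variables by quantifier-free formulae in these indexes. A chosen index
can be remembered in a singleton variable. All such steps are transitions of
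the permitted form. The initial formula fixes only the control location, and
the unsafe formula says that the final location has been reached. By (F1), we
need only consider finite sets of indexes.

A loop ``for all $v$'' first sets $\mathit{Todo}:=\Alive$. It repeatedly
chooses an alive $v\in\mathit{Todo}$, removes it from $\mathit{Todo}$, and
executes the body. Between iterations it may exit, setting
$\Alive:=\Alive\setminus\mathit{Todo}$. On exit, the body has been executed
for every index that is still alive. By waiting until $\mathit{Todo}$ is
empty, the loop can avoid killing any index. Nested loops have the same
properties for tuples. A failed check blocks the run.

\emph{The procedure $\mathsf{Yes}$.} Set $Z:=X_0$ and perform any number of
rounds. In each round, build a new set by adding, one at a time, indexes $y$
for which some alive tuple $(y,\uz)$ satisfies $\psi$ with $X=Z$; then replace
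$Z$ by this set. Finally, choose an alive index in $Z\cap Y$ and return. This
procedure kills nothing. Since $X$ occurs positively, it can return if and
only if $\Alive$ succeeds.

\emph{The procedure $\mathsf{No}(v)$.} All loops here skip the index $v$. Set
$Z:=X_0$ and perform rounds. In each round, check by a loop that no index lies
in $Z\cap Y$. Then, by a loop over all tuples $(y,\uz)$, collect the indexes
$y$ for which $\psi$ holds with $X=Z$, and replace $Z$ by the collected set.
At the start of some round, save a copy of $Z$. At the end of that round or a
later one, the procedure may check by a loop that $Z$ is contained in the
copy, and return.

Suppose that it returns, and let $S$ be the final value of
$\Alive\setminus\{v\}$. Let $Z_0,\dots,Z_n$ be the successive values of $Z$.
For $t<n$, the set $Z_t\cap S$ avoids $Y$, and its image under $\Phi$,
computed in $S$, is contained in $Z_{t+1}$. Also $Z_n\cap S\subseteq Z_l$ for
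some $l<n$. By induction, every stage of the wave in $S$ is contained in one
of $Z_0,\dots,Z_{n-1}$. So $S$ does not succeed. Conversely, if
$\Alive\setminus\{v\}$ does not succeed, the procedure can return without
killing anything, because the wave is eventually periodic.

\emph{The reduction.} Given a two-counter machine $\mathbf P$, consider the
following program.
\begin{enumerate}[(1)]
\item For all $v$, execute $\mathsf{No}(v)$.
\item Simulate $\mathbf P$ from empty counters until it halts, representing
each counter by a set variable. An increment adds an alive index that is not
yet in the set. A decrement removes an alive index from it. The zero branch of
a test is always enabled, and it removes the members of the set from $\Alive$.
\item Execute $\mathsf{Yes}$ and enter the final location.
\end{enumerate}
If $\mathbf P$ halts, start with $\Alive$ equal to a minimal successful set
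that is larger than all the counter values. The program can then reach the
final location without killing any index.

Conversely, suppose that a run reaches the final location. Let
$S_1\supseteq S_2$ be the values of $\Alive$ after phases (1) and (2). By
phase (1) and monotonicity, no set $S_1\setminus\{v\}$ with $v\in S_1$
succeeds. By phase (3), $S_2$ succeeds. Hence $S_2=S_1$, and no index was
killed during the simulation. So the zero branch was taken only on empty
counters, the simulation was exact, and $\mathbf P$ halts.

The system is computable from $\mathbf P$, and it is unsafe if and only if
$\mathbf P$ halts. The halting problem for two-counter machines is
undecidable~\cite{Min}, and therefore so is safety.
\end{proof}

\end{document}
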